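\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry,amsthm,amssymb,amsmath,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}{Problem}

\title{Complete minors with prescribed chromatic numbers in hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hadwiger's conjecture, which asserts that chromatic number $t$ forces a $K_t$-minor, is now known to be wrong by a constant factor. We show that this loss does not grow when the branch-sets are required to have large chromatic number. For all positive integers $k_1,\ldots,k_t$, every graph or hypergraph of chromatic number at least
$$k_1+\cdots+k_t+7t$$
has a $K_t$-minor model whose $i$-th branch-set has chromatic number at least $k_i$. This is best possible apart from the constant $7$.

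The same method shows that every hypergraph with no $K_t$-minor is $(4t-6)$-colorable. Steiner conjectured that $\lceil\frac32(t-1)\rceil$ colors suffice, and the best bound in the literature is $60(t-1)$. Both proofs are elementary and use no earlier result on graph minors.

We give applications to complete minors that can be deleted with little loss of chromatic number, to minors with highly edge-connected branch-sets, and to strong minors in digraphs.
\end{abstract}

\section{Preliminaries}

All hypergraphs are finite, and every hyperedge has at least two vertices. Graphs are the hypergraphs whose hyperedges all have size two. Let $H=(V,E)$ be a hypergraph. A set of vertices is \emph{independent} if it contains no hyperedge. For $X\subseteq V$, we write $\chi(X)$ for the least number of independent sets that partition $X$, and we put $\chi(H):=\chi(V)$.

Two disjoint sets $X,Y\subseteq V$ are \emph{adjacent} if some hyperedge contained in $X\cup Y$ meets both of them. A vertex $v\notin X$ is adjacent to $X$ if $\{v\}$ is. A non-empty set is \emph{connected} if, whenever it is split into two non-empty parts, these parts are adjacent. The \emph{components} of a set are its maximal connected subsets. We use the following immediate facts without further mention.

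\begin{observation}\leavevmode
\begin{enumerate}
\item Singletons and hyperedges are connected. The union of two connected sets is connected if they intersect or are adjacent.
\item If $X$ and $Y$ are adjacent, then so are any two disjoint sets $X'\supseteq X$ and $Y'\supseteq Y$.
\item The components of a set $X$ partition $X$, and each hyperedge contained in $X$ lies in one component.
\item If $u\neq v$ belong to a connected set $X$, then there are hyperedges $e_1,\ldots,e_r\subseteq X$ with $u\in e_1$ and $v\in e_r$ such that consecutive ones intersect.
\end{enumerate}
\end{observation}

A \emph{clique model} is a collection of pairwise disjoint, pairwise adjacent, connected sets, called its \emph{branch-sets}. It is a \emph{$K_t$-minor model} if there are $t$ of them. The existence of such a model is equivalent to $K_t$ being obtainable from $H$ by deletions and contractions of hyperedges~\cite{steiner}, and we then say that $H$ has a \emph{$K_t$-minor}.

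A hypergraph is \emph{Sperner} if no hyperedge is properly contained in another. Deleting the non-minimal hyperedges of $H$ does not change which sets are independent, and it creates no new clique models. This gives the following.

\begin{observation}\label{obs:sperner}
Every hypergraph $H$ has a spanning Sperner subhypergraph that has the same value of $\chi(X)$ for every set $X$, and whose clique models are clique models of $H$. In a Sperner hypergraph, every proper subset of a hyperedge is independent.
\end{observation}

\section{Introduction}

Let $g(t)$ and $h(t)$ be the largest chromatic numbers of a graph and of a hypergraph, respectively, with no $K_t$-minor. The study of these functions goes back to the following conjecture.

\begin{conjecture}[Hadwiger 1943~\cite{hadwiger}]\label{con:hadwiger}
For every $t\ge2$, we have $g(t)=t-1$.
\end{conjecture}

This holds for $t\le6$~\cite{rst}, but it was recently disproved by OpenAI~\cite{openai}. A modification of their construction by Ryan gives $g(t)\ge(\frac32-o(1))t$ for infinitely many $t$; see~\cite[Section~1.1]{pw}. In the other direction, Delcourt and Postle~\cite{dp} showed that $g(t)=O(t\log\log t)$, and Norin and Steiner~\cite{ns} then proved that $g(t)=O(t)$. Postle and Wood~\cite{pw} obtained the explicit bound $g(t)\le30(t-1)$.

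The function $h(t)$ was introduced by Steiner~\cite{steiner}. He proved that $h(t)\le2g(t)$, so that currently $h(t)\le60(t-1)$. He also observed that the complete $3$-uniform hypergraph on $3(t-1)$ vertices has no $K_t$-minor, and proposed that it is extremal.

\begin{conjecture}[Steiner~\cite{steiner}]\label{con:steiner}
For every $t\ge2$, we have $h(t)=\left\lceil\frac32(t-1)\right\rceil$.
\end{conjecture}

A second theme of~\cite{steiner} is that large chromatic number should force complete minors whose branch-sets are much richer than trees. The most direct way to measure this is by the chromatic number of the branch-sets themselves. The argument behind $h(t)\le2g(t)$ contracts maximal connected $2$-colorable sets. If it is run with $k$ colors in place of two, it produces $k$-chromatic branch-sets once the chromatic number exceeds roughly $k\cdot g(t)$. Under Conjecture~\ref{con:hadwiger} this threshold would be about $kt$, which complete graphs show to be necessary. As the conjecture is false, that approach loses a constant factor however large $k$ is.

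\medskip

\paragraph{\textbf{New results.}} Our main result shows that $kt$ is nevertheless the right threshold, up to an additive constant for each branch-set. The chromatic number may even be distributed among the branch-sets in any prescribed way.

\begin{theorem}\label{thm:main}
Let $k_1,\ldots,k_t$ be positive integers, and let $H$ be a hypergraph with
$$\chi(H)\ge k_1+\cdots+k_t+7t.$$
Then $H$ has a $K_t$-minor model $(B_i)_{i=1}^t$ such that $\chi(B_i)\ge k_i$ for every $i\in[t]$.
\end{theorem}

The complete graph on $k_1+\cdots+k_t-1$ vertices has no such model. In particular, when all $k_i$ equal $k$, the threshold is $(1+O(1/k))kt$, uniformly in $t$. An error term linear in $t$ cannot be avoided either: taking all $k_i=1$, the examples of Steiner and of Ryan show that $7$ cannot be replaced by a constant below $\frac12$, even for graphs. To our knowledge, the leading constant $1$ in Theorem~\ref{thm:main} is new for graphs as well.

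If nothing is required of the branch-sets, a simpler version of the proof gives a better bound.

\begin{theorem}\label{thm:bound}
For every $t\ge2$, every hypergraph with no $K_t$-minor is $(4t-6)$-colorable. That is, $h(t)\le4t-6$.
\end{theorem}

This is within a factor $\frac83$ of Conjecture~\ref{con:steiner}. It also shows that the bound $4t-4$, proved in~\cite{steiner} for the fractional chromatic number, holds for the chromatic number itself. We do not settle Conjecture~\ref{con:steiner}. It remains open even for $t=3$, and for $3\le t\le6$ the bound $2t-2$ from~\cite{steiner} is better than ours. The conjecture suggests the following common strengthening of our two theorems.

\begin{problem}
Does Theorem~\ref{thm:main} hold with $\frac12t$ in place of $7t$?
\end{problem}

Our proofs build on two earlier ideas. The first comes from the proof by Reed and Seymour~\cite{rs} that graphs with no $K_t$-minor have fractional chromatic number at most $2(t-1)$. They maintain a clique model around each unprocessed component, and either add a new branch-set or extend an old one along a path. The second is the use of maximal connected colorable sets, due to M\'esz\'aros and Steiner~\cite{ms,steiner}.

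When a branch-set is extended along a path, the first vertex of the path may be unable to take the colors of that branch-set. Reed and Seymour can afford to discard such vertices, whereas we have to color them. In general one cannot keep all the branch-sets in their process $2$-colorable, as Scott, Seymour and Wood~\cite{ssw} showed. We therefore maintain \emph{two} clique models, which are allowed to overlap. A path is added to one branch-set of each model, and each of its ends takes colors from the branch-set at the opposite end. When no such path exists, one of the models can be given a new branch-set.

\medskip

\paragraph{\textbf{Applications.}} We give three consequences. The first says that a complete minor can be removed while keeping almost all of the chromatic number.

\begin{corollary}\label{cor:delete}
Every hypergraph $H$ with $\chi(H)\ge8t+8$ has a $K_t$-minor model such that the vertices outside its branch-sets induce a hypergraph of chromatic number at least $\chi(H)-8t-7$.
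\end{corollary}

The second concerns edge-connectivity, which was studied in~\cite{steiner}. A single vertex is regarded as $k$-edge-connected.

\begin{corollary}\label{cor:conn}
Let $k\ge1$ and $t\ge2$ be integers, and let $G$ be a graph.
\begin{enumerate}
\item If $\chi(G)\ge(k+8)t$, then $G$ has a $K_t$-minor model in which every branch-set contains a $k$-edge-connected subgraph with at least two vertices.
\item If $\chi(G)>k(4t-6)$, then $G$ has a $K_t$-minor model in which every branch-set induces a $k$-edge-connected subgraph, and any two branch-sets are joined by at least $k$ edges.
\end{enumerate}
\end{corollary}

The complete graph on $(k+1)t-1$ vertices shows that (1) is asymptotically sharp as $k\to\infty$. For $k\ge2$, the complete graph on $(k+1)(t-1)$ vertices shows that (2) is sharp up to a factor $4$.

The third application is to loopless digraphs. The \emph{dichromatic number} $\vec\chi(D)$ is the least number of acyclic induced subdigraphs that partition $D$. A \emph{strong $K_t$-minor model} consists of $t$ disjoint vertex sets that induce strongly connected subdigraphs, with arcs in both directions between any two of them. The best previous bound on the dichromatic number of digraphs with no such model was $2g(t)$~\cite{ms}.

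\begin{corollary}\label{cor:digraph}
Let $D$ be a digraph, and let $t\ge2$ and $k_1,\ldots,k_t\ge1$ be integers.
\begin{enumerate}
\item If $\vec\chi(D)\ge k_1+\cdots+k_t+7t$, then $D$ has a strong $K_t$-minor model $(B_i)_{i=1}^t$ with $\vec\chi(D[B_i])\ge k_i$ for every $i\in[t]$.
\item If $\vec\chi(D)>4t-6$, then $D$ has a strong $K_t$-minor model.
\end{enumerate}
\end{corollary}

\paragraph{\textbf{Structure of the paper.}} Section~\ref{sec:proofs} develops the method and uses it to prove first Theorem~\ref{thm:bound} and then Theorem~\ref{thm:main}. The three corollaries are derived in Section~\ref{sec:applications}.

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:bound}}\label{sec:proofs}

Throughout this section $H=(V,E)$ is a Sperner hypergraph. By Observation~\ref{obs:sperner}, this loses no generality in either theorem.

We group the colors into palettes. Fix a finite set of \emph{labels}, and for each label $c$ an integer $r_c\ge2$, the size of its palette. Both theorems are proved by induction on coloring problems in which some labels are forbidden at some vertices.

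\begin{definition}
An \emph{instance} consists of a connected set $K\subseteq V$ and a set $N_c\subseteq K$ for each label $c$. The label $c$ is \emph{active} if $N_c\neq\emptyset$.

For a set $C$ of labels, a \emph{$C$-piece} is a connected set $P\subseteq K$ that has a partition into possibly empty sets $(P_c)_{c\in C}$ with
$$P_c\cap N_c=\emptyset\qquad\text{and}\qquad\chi(P_c)\le r_c\qquad\text{for all }c\in C.$$
It is \emph{maximal} if no proper superset of it is a $C$-piece. The instance is \emph{solvable} if $K$ is a $C$-piece when $C$ is the set of all labels.
\end{definition}

A solvable instance satisfies $\chi(K)\le\sum_cr_c$. For $P\subseteq K$, let $N(P)$ be the set of vertices in $K\setminus P$ that are adjacent to $P$. Our first lemma says that once a maximal piece has been colored, it is enough to forbid its labels on $N(P)$. Its proof adapts the maximality argument of~\cite{steiner}.

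\begin{lemma}\label{lem:extend}
Let $P$ be a maximal $C$-piece of an instance $(K,(N_c))$. Suppose that for each component $K'$ of $K\setminus P$ there is a solvable instance $(K',(N'_c))$ with
$$N'_c\supseteq N_c\cap K'\quad\text{for all labels }c,\qquad N'_c\supseteq N(P)\cap K'\quad\text{for all }c\in C.$$
Then $(K,(N_c))$ is solvable.
\end{lemma}

\begin{proof}
Fix a partition $(P_c)_{c\in C}$ as in the definition, and put $P_c:=\emptyset$ for $c\notin C$. Combining the solutions of the components gives a partition $(W_c)$ of $K\setminus P$ with $W_c\cap N_c=\emptyset$ and $\chi(W_c)\le r_c$ for all $c$. Moreover, $W_c\cap N(P)=\emptyset$ for $c\in C$. It suffices to show that $W_c$ is not adjacent to $P$ for any $c\in C$, since then the sets $P_c\cup W_c$ solve the instance.

Suppose that $W_c$ is adjacent to $P$ for some $c\in C$. Among the hyperedges $e\subseteq P\cup W_c$ that meet both sets, choose one for which $Q:=e\setminus P$ is inclusion-wise minimal. As $Q$ avoids $N(P)$, we have $|Q|\ge2$.

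Let $f\subseteq P_c\cup Q$ be a hyperedge that meets $Q$. Since $Q$ is a proper subset of $e$, it is independent, so $f$ also meets $P$. The choice of $e$ now gives $Q\subseteq f$. Hence a proper $r_c$-coloring of $P_c$ extends to $P_c\cup Q$: any assignment that uses two different colors on $Q$ will do. Since $Q\cap N_c=\emptyset$ and $P\cup Q=P\cup e$ is connected, $P\cup Q$ is a $C$-piece. This contradicts the maximality of $P$.
\end{proof}

The next lemma provides the paths along which branch-sets will be extended.

\begin{lemma}\label{lem:path}
Let $L$ be a connected set, and let $N,N'$ be disjoint non-empty subsets of $L$. Then there is a connected set $P\subseteq L$ that meets both $N$ and $N'$ and has a partition $P=R\cup R'$ with
$$R\cap N=\emptyset,\qquad R'\cap N'=\emptyset,\qquad\chi(R)\le2,\qquad\chi(R')\le2.$$
\end{lemma}

\begin{proof}
Take a shortest sequence $e_1,\ldots,e_r$ of hyperedges in $L$ such that $e_1$ meets $N$, $e_r$ meets $N'$, and consecutive terms intersect. Let $P$ be their union. By minimality, only $e_1$ meets $N$, only $e_r$ meets $N'$, and non-consecutive terms are disjoint. Thus $P$ is partitioned into the layers
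$$L_0:=e_1\cap N,\qquad L_1:=e_1\setminus N,\qquad L_i:=e_i\setminus e_{i-1}\quad(2\le i\le r),$$
with $P\cap N=L_0$ and $P\cap N'\subseteq L_r$. Each layer is a proper subset of a hyperedge, and so is independent. For $L_0$ this holds because $e_1$ contains a vertex of $e_2$ if $r\ge2$, and a vertex of $N'$ if $r=1$.

No hyperedge $f\subseteq P$ meets two layers $L_i$ and $L_j$ with $j\ge i+3$. Otherwise $e_1,\ldots,e_i,f,e_j,\ldots,e_r$ would be a shorter sequence, where for $i=0$ the sequence starts with $f$.

We now color the layers with the colors $1,2,3,4$. Give $L_0$ color $1$ and $L_r$ color $3$. Then color $L_1,\ldots,L_{r-1}$ in turn, each time avoiding the color of $L_r$ and the colors of the at most two immediately preceding layers. Distinct layers whose indices differ by at most two get different colors, so this is a proper coloring of $P$. Let $R'$ consist of the vertices colored $1$ or $2$, and let $R$ consist of those colored $3$ or $4$.
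\end{proof}

The following dichotomy is the key step.

\begin{lemma}\label{lem:dichotomy}
Let $(K,(N_c))$ be an instance, and let $A$ and $B$ be disjoint sets of active labels. Then at least one of the following holds.
\begin{enumerate}[\rm(i)]
\item For some $a\in A$ and $b\in B$, there is an $\{a,b\}$-piece that meets both $N_a$ and $N_b$.
\item For some $F\in\{A,B\}$, there is a connected set $S\subseteq K$ with $\chi(S)\le2$ that meets $N_c$ for every $c\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $N_c=K$ for all $c\in A\cup B$, then any single vertex satisfies (ii). Otherwise, choose a connected set $D\subseteq K$ that is inclusion-wise maximal subject to being disjoint from $N_a$ for at least one $a\in A\cup B$. By symmetry, we may assume that $a\in A$.

Since $a$ is active, $D\neq K$. So some hyperedge $e\subseteq K$ meets both $D$ and $K\setminus D$. By the maximality of $D$, the connected set $L:=D\cup e$ meets $N_c$ for every $c\in A\cup B$.

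If $e$ meets $N_b$ for every $b\in B$, then (ii) holds with $S=e$; note that $\chi(e)=2$ because $H$ is Sperner. Otherwise, pick $b\in B$ with $e\cap N_b=\emptyset$. As $N_a\cap L\subseteq e$, the non-empty sets $N_a\cap L$ and $N_b\cap L$ are disjoint. Applying Lemma~\ref{lem:path} to them gives (i), with $P_a:=R$ and $P_b:=R'$.
\end{proof}

We next describe the two clique models. Some of the labels are designated as \emph{ordinary}, and these have $r_c=2$.

\begin{definition}
An \emph{anchoring} of an instance $(K,(N_c))$ consists of a partition of the active ordinary labels into two possibly empty \emph{families} $A$ and $B$, together with a connected set $X_c\subseteq V\setminus K$ for each $c\in A\cup B$, such that:
\begin{enumerate}[\rm({A}1)]
\item every vertex of $N_c$ is adjacent to $X_c$;
\item each of $(X_a)_{a\in A}$ and $(X_b)_{b\in B}$ is a clique model.
\end{enumerate}
\end{definition}

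Sets belonging to different families may intersect. By (A1), every subset of $K$ that meets $N_c$ is adjacent to $X_c$. Whenever we pass to a smaller instance, the labels that become inactive are removed from their families.

\begin{lemma}\label{lem:step}
Suppose that an anchored instance $(K,(N_c))$ has an inactive ordinary label. Then there are a set $C$ of ordinary labels and a maximal $C$-piece $P$ with the following property. For each component $K'$ of $K\setminus P$, the instance on $K'$ given by
$$N'_c:=\begin{cases}(N_c\cup N(P))\cap K'&\text{if }c\in C,\\ N_c\cap K'&\text{if }c\notin C\end{cases}$$
is anchored by the sets $X'_c:=X_c\cup P$ for $c\in C$ and $X'_c:=X_c$ for $c\notin C$. Here $X_c:=\emptyset$ if $c$ was inactive, and no label moves from one family to the other.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:dichotomy} to the two families.

In outcome (i), let $C:=\{a,b\}$ and extend the given piece to a maximal $C$-piece $P$. Then $P$ is adjacent to $X_a$ and to $X_b$, so $X_a\cup P$ and $X_b\cup P$ are connected. As $P$ lies in $K$ and is added to only one branch-set of each model, (A2) is preserved.

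In outcome (ii), let $c$ be an inactive ordinary label and put $C:=\{c\}$. Since $N_c=\emptyset$, the set $S$ is a $C$-piece. Extend it to a maximal $C$-piece $P$. Then $P$ is adjacent to every branch-set of the family $F$. Adding $c$ to $F$, with branch-set $P$, therefore preserves (A2).

In both outcomes (A1) is preserved, because the vertices of $N(P)$ are adjacent to $P$.
\end{proof}

These lemmas already give the bound on $h(t)$.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Suppose that $H$ has no $K_t$-minor. We use $2t-3$ labels, all of them ordinary, and show by induction on $|K|$ that every anchored instance $(K,(N_c))$ is solvable.

The connected set $K$ is adjacent to $X_c$ for every active label $c$. So $K$ extends each of the two clique models by one more branch-set, and hence each family has at most $t-2$ labels. Thus some label is inactive. Take $C$ and $P$ from Lemma~\ref{lem:step}. The resulting instances on the components of $K\setminus P$, if there are any, are anchored and smaller, so they are solvable. By Lemma~\ref{lem:extend}, so is $(K,(N_c))$.

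Each component of $V$, with all sets $N_c$ empty, is an anchored instance. Hence $\chi(H)\le2(2t-3)=4t-6$.
\end{proof}

In the setting of Theorem~\ref{thm:main}, the hypergraph may contain large clique models, so we may run out of ordinary labels. When this happens, one of the two models has at least $t$ branch-sets, and we attach a set of chromatic number at least $k_i$ to one of them. Later it may be the other model that is large. We then connect the same set to that model by a path. This is needed only once for each such set, and costs only two extra colors.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $H$ has no $K_t$-minor model as in the statement. We use $2t-1$ ordinary labels. For each $i\in[t]$ we use two further labels $p_i$ and $q_i$, with $r_{p_i}:=\max\{k_i,2\}$ and $r_{q_i}:=2$. The total number of colors is
\begin{equation}\label{eq:count}
2(2t-1)+\sum_{i=1}^t\bigl(\max\{k_i,2\}+2\bigr)<k_1+\cdots+k_t+7t.
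\end{equation}

Call an index $i\in[t]$ \emph{live} in an instance if $N_{p_i}\neq\emptyset$. A \emph{decoration} of an anchored instance assigns to every live index $i$ a connected set $Y_i\subseteq V\setminus K$ and one or two labels from $A\cup B$, called the \emph{hosts} of $i$, at most one from each family. We require the following.
\begin{enumerate}[\rm(D1)]
\item The sets $Y_i$ are pairwise disjoint, $\chi(Y_i)\ge k_i$, and every vertex of $N_{p_i}$ is adjacent to $Y_i$.
\item If $c$ is a host of $i$, then $Y_i\subseteq X_c$ and $N_{p_i}\subseteq N_c$. No label is a host of two indices.
\item If a live index $i$ has no host in a family $F$, then $Y_i\cap X_c=\emptyset$ for all $c\in F$.
\item For every $i\in[t]$ we have $N_{q_i}\subseteq N_{p_i}$, and $N_{q_i}=\emptyset$ unless $i$ has two hosts.
\end{enumerate}

We show by induction on $|K|$ that every decorated instance $(K,(N_c))$ is solvable. Applied to the components of $V$, with all sets $N_c$ empty, this contradicts the assumption on $\chi(H)$ by~\eqref{eq:count}.

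In each of the three cases below, we choose a set $C$ of labels and a maximal $C$-piece $P$. For each component $K'$ of $K\setminus P$, we then define a decorated instance on $K'$ that satisfies the two inclusions in Lemma~\ref{lem:extend}. That lemma and the induction hypothesis complete the case.

Unless stated otherwise, $N'_c:=N_c\cap K'$, and the sets $X_c$, the sets $Y_i$ and the hosts are unchanged. Indices that are no longer live in $K'$ lose their sets $Y_i$ and their hosts. This causes no difficulty: by (D2) the hosts of a live index stay active, and by (D4) an index that is not live has $N'_{q_i}=\emptyset$.

\medskip

\paragraph{\textbf{Case 1.}} Some ordinary label is inactive.

Take $C$, $P$ and the new anchored instances from Lemma~\ref{lem:step}. The sets $X_c$ gain only vertices of $P$, and $P$ is disjoint from every $Y_i$. The sets $N_{p_i}$ and $N_{q_i}$ are merely restricted to $K'$. Hence (D1)--(D4) are preserved.

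\medskip

In the remaining cases all $2t-1$ ordinary labels are active. By symmetry, we may assume that $|B|\ge t$.

\medskip

\paragraph{\textbf{Case 2.}} Some live index $i$ has no host in $B$.

Then $i$ has a host $a\in A$, and $N_{q_i}=\emptyset$ by (D4). At most $t-1$ labels of $B$ are hosts, so we can choose $b\in B$ that is not a host. Put $C:=\{b,q_i\}$.

There is a $C$-piece that meets both $N_b$ and $N_{p_i}$. If these two sets intersect, take a single common vertex and give it the label $q_i$. Otherwise, apply Lemma~\ref{lem:path} with $L=K$, $N=N_b$ and $N'=N_{p_i}$, and give $R$ the label $b$ and $R'$ the label $q_i$. Extend this piece to a maximal $C$-piece $P$.

We make $b$ a second host of $i$, and put
$$Y'_i:=Y_i\cup P,\qquad X'_a:=X_a\cup P,\qquad X'_b:=X_b\cup Y_i\cup P,$$
$$N'_c:=(N_c\cup N(P))\cap K'\quad\text{for }c\in\{a,p_i,q_i\},\qquad N'_b:=(N_b\cup N_{p_i}\cup N(P))\cap K'.$$

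The set $P$ is adjacent to $Y_i$ and to $X_b$, and $Y_i\subseteq X_a$. So $Y'_i$, $X'_a$ and $X'_b$ are connected. By (D3), $Y_i$ is disjoint from all branch-sets of the family $B$, and $P$ is disjoint from those of both families. Thus (A2) is preserved. The vertices of $N_{p_i}$ are adjacent to $Y_i$ and those of $N(P)$ are adjacent to $P$, which gives (A1) and (D1). Conditions (D2) and (D4) are immediate from the definitions. Finally, (D3) is preserved because $i$ now has a host in each family, and $Y_i\cup P$ is disjoint from $Y_j$ for every live $j\neq i$.

\medskip

\paragraph{\textbf{Case 3.}} Every live index has a host in $B$.

If all $t$ indices were live, the branch-sets of their hosts in $B$ would form a $K_t$-minor model. By (D1) and (D2), its $i$-th branch-set would have chromatic number at least $k_i$, contrary to our assumption. So some index $i$ is not live, and $N_{p_i}=N_{q_i}=\emptyset$. Again we can choose $b\in B$ that is not a host. Put $C:=\{p_i\}$, and let $P$ be a maximal $C$-piece that contains a vertex of $N_b$. If $P=K$, the instance is solvable, so assume that $P\neq K$.

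We claim that $\chi(P)\ge k_i$. Take a hyperedge $e\subseteq K$ that meets both $P$ and $K\setminus P$. The set $e\setminus P$ is independent, so $\chi(P\cup e)\le\chi(P)+1$. If $\chi(P)<k_i$, then $P\cup e$ would be a larger $C$-piece. This proves the claim.

We make $b$ the only host of $i$, and put
$$Y'_i:=P,\qquad X'_b:=X_b\cup P,\qquad N'_{p_i}:=N(P)\cap K',\qquad N'_b:=(N_b\cup N(P))\cap K'.$$

As $P$ meets $N_b$, the set $X'_b$ is connected, and (A1) and (A2) are preserved. Since $P\subseteq K$, it is disjoint from the other sets $Y_j$ and from all branch-sets of the family $A$. Together with $\chi(P)\ge k_i$, this gives (D1) and (D3). Conditions (D2) and (D4) are immediate.

\medskip

This completes the induction and the proof.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Deleting a complete minor}

\begin{proof}[Proof of Corollary~\ref{cor:delete}]
Apply Theorem~\ref{thm:main} with $t+1$ branch-sets, taking $k_1=\cdots=k_t=1$ and $k_{t+1}=\chi(H)-8t-7\ge1$. This is possible because $k_1+\cdots+k_{t+1}+7(t+1)=\chi(H)$. The first $t$ branch-sets form the required model, and $B_{t+1}$ lies outside them.
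\end{proof}

\subsection{Edge-connectivity of branch-sets}

For a graph $G$, let $H_k(G)$ be the hypergraph on $V(G)$ whose hyperedges are the sets of at least two vertices that induce $k$-edge-connected subgraphs. We use the following three facts from~\cite[Section~4.1]{steiner}.
\begin{enumerate}[(a)]
\item Every graph of chromatic number greater than $k$ has a $k$-edge-connected subgraph with at least two vertices.
\item Every connected set of $H_k(G)$ induces a $k$-edge-connected subgraph of $G$.
\item $\chi(G)\le k\,\chi(H_k(G))$.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{cor:conn}]
For (1), apply Theorem~\ref{thm:main} to $G$ with all $k_i=k+1$, and use (a) in each branch-set.

For (2), fact (c) gives $\chi(H_k(G))>4t-6$, so $H_k(G)$ has a $K_t$-minor model by Theorem~\ref{thm:bound}. Its branch-sets induce $k$-edge-connected subgraphs by (b). The union of any two branch-sets contains a $k$-edge-connected subgraph that meets both, so at least $k$ edges of $G$ join them.
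\end{proof}

\subsection{Strong minors in digraphs}

\begin{proof}[Proof of Corollary~\ref{cor:digraph}]
As in~\cite{steiner}, let $H$ be the hypergraph on $V(D)$ whose hyperedges are the vertex sets of the directed cycles of $D$. Then $\chi(X)=\vec\chi(D[X])$ for every $X\subseteq V(D)$.

If two sets are adjacent in $H$, then some directed cycle within their union meets both, so $D$ has arcs between them in both directions. In particular, a connected set of $H$ has arcs in both directions across each of its bipartitions, and hence induces a strongly connected subdigraph. Thus every $K_t$-minor model of $H$ is a strong $K_t$-minor model of $D$. Statements (1) and (2) now follow from Theorems~\ref{thm:main} and~\ref{thm:bound}, respectively.
\end{proof}

\end{document}
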